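\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qlbar}{\overline{\mathbb{Q}}_\ell}
\newcommand{\kbar}{\overline{k}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cF}{\mathcal{F}}
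\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\FT}{FT}

\begin{document}

\title{Supercuspidal components of level one cusp forms over $\F_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a finite field, and let $F=k((1/t))$.
We determine the supercuspidal representations $\pi$ of $\GL_n(F)$
that are components of cuspidal automorphic representations over $k(t)$
unramified at every finite place.
It suffices that the central character of $\pi$ be trivial on $k^\times$
and that the conductor exponent of $\pi\times\pi^\vee$ be at least $2(n^2-1)$,
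and all other examples are induced from such representations
over constant field extensions.
Equivalently, we decide when an irreducible local Galois representation
can be globalized without the auxiliary tame point
of the Katz--Gabber theorem.
There is no restriction on $k$ or $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field with $q$ elements and characteristic $p$,
let $F=k((1/t))$, and let $\Gamma=\GL_n(k[t])$.
A basic question about $\Gamma$ is which discrete series representations
of $\GL_n(F)$ occur among the functions on $\Gamma\backslash\GL_n(F)$.
For $\SL_2(\Z)$, the answer to the corresponding question
is the list of weights $12,16,18,20,\dots$ of cusp forms.

For supercuspidal representations, every obstruction disappears
if one allows ramification at a second place.
By a theorem of Katz and Gabber \cite[Main Theorem~1.4.1]{katz},
which extends work of Harbater \cite{harbater} on $p$-groups,
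a Galois representation of $F$ with finite image
extends to $\Gm$ with tame ramification at $0$.
Henniart and Lomel\'i \cite{HL} used this theorem to globalize
supercuspidal representations of $\GL_n(F)$,
and Gan and Lomel\'i \cite{GL} treated all reductive groups
by means of Poincar\'e series, again with auxiliary ramification.

We determine here exactly when the second place is unnecessary.
Section~\ref{s:automorphic} gives the automorphic form of the answer,
and Section~\ref{s:galois} gives the Galois form.

\subsection{Supercuspidal representations of level one}
\label{s:automorphic}

Supercuspidal representations are understood to be irreducible.

\begin{definition}
A supercuspidal representation of $\GL_n(F)$ has \defi{level one}
if it is the component at $\infty$ of a cuspidal automorphic representation
of $\GL_n$ over $k(t)$ that is unramified at all other places.
\end{definition}

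Let $\cW_F$ be the Weil group of $F$, and let $I$ be its inertia subgroup.
Representations of $\cW_F$ will be finite-dimensional
and will have finite image on $I$.
Write $a(\cdot)$ and $\Sw(\cdot)$ for the Artin and Swan conductor exponents.
The local Langlands correspondence \cite{LRS} matches
the supercuspidal representations $\pi$ of $\GL_n(F)$
with the irreducible $n$-dimensional representations $W$ of $\cW_F$.
Let $F_r=\F_{q^r}((1/t))$.

\begin{definition}
\label{D:unobstructed}
An irreducible $n$-dimensional representation $W$ of $\cW_F$,
or of $\cW_{F_r}$, is \defi{unobstructed} if
\begin{enumerate}[\upshape (i)]
\item the restriction of $\det W$ to $I$ has $p$-power order, and
\item $a(\End W)\ge 2(n^2-1)$.
\end{enumerate}
\end{definition}

In terms of $\pi$, condition (i) says that the central character
$\omega_\pi$ is trivial on $k^\times$,
and the left side of (ii) is the conductor exponent of $\pi\times\pi^\vee$.

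\begin{theorem}
\label{T:main}
Let $\pi$ be a supercuspidal representation of $\GL_n(F)$ with parameter $W$.
Then $\pi$ has level one if and only if
$W\simeq\Ind_{\cW_{F_r}}^{\cW_F}W'$ for some $r\ge1$
and some unobstructed $W'$.
In particular, $\pi$ has level one if $W$ is unobstructed.
\end{theorem}

The criterion can often be read off from the depth of $\pi$,
which is the slope $\Sw(W)/n$ of $W$.
Call $\pi$ \defi{minimal} if no twist of $\pi$ by a character of $F^\times$
has smaller depth.

\begin{corollary}
\label{C:explicit}
Let $n\ge2$, and let $\pi$ be a supercuspidal representation of $\GL_n(F)$
with $\omega_\pi|_{k^\times}=1$.
\begin{enumerate}[\upshape (a)]
\item If every twist of $\pi$ has depth greater than $2$,
then $\pi$ has level one.
\item If $\pi$ has depth $s/n$ with $\gcd(s,n)=1$,
then $\pi$ has level one if and only if $s>n$.
\item If $n=2$ and $\pi$ is minimal, then $\pi$ has level one if and only if
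its depth is at least $3/2$ or its parameter is induced from a character
of $F_2^\times$ trivial on $\F_{q^2}^\times$.
\end{enumerate}
\end{corollary}

\begin{remark}
The field $k$ stays fixed in these statements.
Thus they apply to $q=2$, where one cannot expect to argue
that a main term in a trace formula dominates.
They also apply when $p$ divides $n$.
We do not treat discrete series representations that are not supercuspidal,
or places of degree greater than $1$.
\end{remark}

\subsection{Extension to the affine line}
\label{s:galois}

Fix a prime $\ell\ne p$ and an isomorphism $\Qlbar\simeq\mathbb{C}$.
Say that a representation of $\cW_F$ \defi{extends}
if it is the local representation at $\infty$
of a lisse Weil $\Qlbar$-sheaf on $\Aff^1_k$.
By Lafforgue's theorem, Theorem~\ref{T:main} is equivalent to the following.

\begin{theorem}
\label{T:galois}
An irreducible representation of $\cW_F$ extends if and only if
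it is induced from an unobstructed representation of $\cW_{F_r}$
for some $r\ge1$.
\end{theorem}

This settles the one-point irreducible case, over a fixed finite field,
of the Deligne--Simpson problem,
which asks for the local systems with given local monodromy.
For the tame complex problem, see \cite{CBH,shu}.
For irregular connections in characteristic $0$,
see Hiroe \cite{hiroe} for unramified formal types
and \cite{KLMNS,JY,KW} for Coxeter and isoclinic ones.
On $\Aff^1$ in characteristic $p$,
the closest earlier work that we know concerns rigid local systems:
the Airy sheaves (see \cite{JKY} and its references)
and the sheaves produced by the algorithm of Katz and Arinkin
\cite{rigid,arinkin}.
For these, equality holds in Definition~\ref{D:unobstructed}(ii).

The necessity of our conditions is the usual Euler characteristic argument
(compare \cite[Chapter~1]{rigid}); the new assertion is their sufficiency.
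In Section~\ref{s:fourier} we prepare a reduction to slope at least $2$
by twists and local Fourier transforms,
a type of induction used by Henniart \cite{henniart}
and by Arinkin \cite{arinkin}.
In Section~\ref{s:forms}, which contains the main construction,
we put the inducing subgroup of $\pi$ in an explicit position
in which its intersection with $\Gamma$ has a fixed vector
in the inducing representation.
The idea of testing automorphic data on such intersections
is familiar from Poincar\'e series and from Yun's work \cite{yun}.
Section~\ref{s:classification} completes the proofs.

\section{Representations of $\GL_n(F)$}
\label{s:reps}

This section collects the known results that we use.
Put $u=1/t$ and $\oo=k[[u]]$.
Fix a nontrivial character $\psi_0$ of $k$,
and define a character $\psi$ of $F$ by $\psi(\sum c_iu^i)=\psi_0(c_0)$.

\subsection{Cusp forms and sheaves}

\begin{proposition}
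\label{P:dictionary}
Let $\pi$ be a supercuspidal representation of $\GL_n(F)$ with parameter $W$.
The following are equivalent:
\begin{enumerate}[\upshape (i)]
\item There is a nonzero $\Gamma$-invariant linear form on $\pi$.
\item The representation $\pi$ has level one.
\item The representation $W$ extends.
\end{enumerate}
\end{proposition}

\begin{proof}
All three conditions are invariant under unramified twists,
so we may assume that $\omega_\pi$ has finite order.
Let $\mathbf{A}$ be the ad\`ele ring of $k(t)$.
Since $k[t]$ is a principal ideal domain,
\[
 \GL_n(k(t))\backslash\GL_n(\mathbf{A})/
 \textstyle\prod_{v\ne\infty}\GL_n(\mathcal{O}_v)
 =\Gamma\backslash\GL_n(F).
\]

(i)$\Rightarrow$(ii):
An invariant form embeds $\pi$ in the smooth functions on this set.
The center of $\GL_n(\mathbf{A})$ acts on the image through
$F^\times/k^\times$, by $\omega_\pi$.
Each value of a constant term along a proper parabolic subgroup
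is a linear form on a Jacquet module of $\pi$, so it is zero.
Thus the image consists of cusp forms.
The space of cusp forms with a given central character of finite order
is semisimple, so (ii) follows.

(ii)$\Rightarrow$(i): Evaluate cusp forms at the identity.

(ii)$\Leftrightarrow$(iii):
A sheaf extending $W$ is irreducible and has determinant of finite order,
so it is an \'etale sheaf \cite[1.3.14]{deligne}.
Now apply the global Langlands correspondence and its compatibility
with the local one \cite[Th\'eor\`eme~VI.9, Corollaire~VII.5]{lafforgue}.
\end{proof}

\begin{remark}
\label{R:twist}
A character of $F^\times$ extends if and only if it is trivial on $k^\times$.
Twisting by such a character preserves both the property of extending
and the property of being unobstructed.
Every character of $F^\times$ is the product of such a character and a tame one,
and tame twists do not change the depth.
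So every $\pi$ can be made minimal by a twist of this kind.
\end{remark}

\subsection{Types}
\label{s:types}

Let $n\ge2$, and let $\pi$ be a supercuspidal representation of $\GL_n(F)$
of positive depth, with parameter $W$.
By Bushnell and Kutzko \cite[Chapters 3, 5, 6 and (8.4.1)]{BK},
there are a field $E=F[\beta]\subseteq\End_F(F^n)$,
with ramification index $e$, residue field $k_E$ and uniformizer $\varpi$,
and a chain of $\oo_E$-lattices $L_i=\varpi^iL_0$ in $F^n$,
having the properties below.
We write $\fP^j=\{x: xL_i\subseteq L_{i+j}\text{ for all }i\}$
and $\fA=\fP^0$, we put $U^j=1+\fP^j$ for $j\ge1$,
and we define $s\ge1$ by $\beta L_i=L_{i-s}$.
\begin{enumerate}[\upshape (T1)]
\item We have $\pi=\cInd_{E^\times J}^{\GL_n(F)}\Lambda$,
where $J$ is a group normalized by $E^\times$ such that
$\oo_E^\times U^{\lceil s/2\rceil}\le J\le\fA^\times$.
\item We have $J=\GL_{\oo_E}(L_1)\,J^1$, where $J^1=J\cap U^1$.
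Thus $J/J^1\simeq\GL_{k_E}(L_1/L_2)$.
\item We have $\Lambda|_J=\kappa\otimes\sigma$,
where $\kappa$ is a representation of $J$
and $\sigma$ is an irreducible cuspidal representation of $J/J^1$.
\item The group $U^{\lfloor s/2\rfloor+1}$ acts on $\Lambda$
by the character $\psi_\beta(1+y)=\psi(\tr\beta y)$.
\item The depth of $\pi$ is $s/e$,
and exactly $n/e$ unramified characters fix $\pi$ under twisting.
\end{enumerate}
The conductor exponent of $\pi$ is $n(1+s/e)$ \cite{bushnell},
so the slope of $W$ is $s/e$.
The second part of (T5) says that $\dim\End_I(W)=n/e$.

We also need two cases of the conductor formula of
Bushnell, Henniart and Kutzko \cite[Theorem~6.5]{BHK}.
Suppose that either $e=n$ and $\gcd(s,n)=1$,
or $e=1$ and the residue class of $u^s\beta$ generates $k_E$ over $k$.
Then
\begin{equation}
\label{E:BHK}
 a(\End W)=n^2\left(1+\frac se\Bigl(1-\frac1{[E:F]}\Bigr)\right)-\frac ne .
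\end{equation}

\begin{lemma}
\label{L:types}
With the notation above, the following hold.
\begin{enumerate}[\upshape (a)]
\item If $x\in J$ and $\gamma\in u^{\Z}\beta^{\Z}$,
then $\gamma x-x\gamma\in\gamma\fP^{\lceil s/2\rceil}$.
\item If $\pi$ is minimal and $e\mid s$,
then the residue class of $u^{s/e}\beta$ does not lie in $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (T4), $x$ fixes the character $\psi_\beta$ of $U^{\lfloor s/2\rfloor+1}$.
The annihilator of $\fP^j$ under $\psi\circ\tr$ is $\fP^{1-j}$,
so $x^{-1}\beta x-\beta\in\fP^{-\lfloor s/2\rfloor}$.
Hence conjugation by $\beta$ fixes the class of $x$
in $\fA/\fP^{\lceil s/2\rceil}$, and so does conjugation by $\gamma$.

(b) Otherwise $\psi_\beta$ agrees on $U^s$ with $\chi\circ\det$
for some character $\chi$ of $F^\times$.
The twist of $\pi$ by $\chi^{-1}$ then has a nonzero $U^s$-fixed vector,
so its depth is at most $(s-1)/e$.
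\end{proof}

\section{Ramification and the Fourier transform}
\label{s:fourier}

Let $\kbar$ be an algebraic closure of $k$.
Euler characteristics are computed over $\kbar$.

\subsection{The Euler characteristic}

Let $j\colon\Aff^1\to\PP^1$ be the inclusion.
For a lisse sheaf $\cF$ on $\Aff^1$, with local representation $\cF_\infty$,
the Grothendieck--Ogg--Shafarevich formula gives
\begin{equation}
\label{E:GOS}
 \chi(\PP^1,j_*\cF)=2\operatorname{rank}\cF-a(\cF_\infty).
\end{equation}
The groups $H^0$ and $H^2$ here are the invariants and, up to a twist,
the coinvariants of the geometric fundamental group.

\begin{proposition}
\label{P:necessity}
If an irreducible representation $W$ of $\cW_F$ extends,
then it is induced from an unobstructed representation of some $\cW_{F_r}$.
\end{proposition}

\begin{proof}
A sheaf extending $W$ is irreducible.
By Clifford theory, it is the direct image of a geometrically irreducible
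lisse Weil sheaf $\cF'$ on the affine line over some $\F_{q^r}$.
Then $W$ is induced from $W'=\cF'_\infty$, so $W'$ is irreducible.
Since $\Aff^1_{\kbar}$ has no nontrivial tame covers,
$\det W'|_I$ has $p$-power order.
By Schur's lemma, $\chi(\PP^1,j_*\End\cF')\le2$,
and \eqref{E:GOS} turns this into Definition~\ref{D:unobstructed}(ii).
\end{proof}

\subsection{The local Fourier transform}

We use the following results of Laumon
\cite[\S\S1.2, 2.3--2.5]{laumon}.
They hold over $k$ and over $\kbar$, compatibly with base change.
Let $\FT$ be the Fourier transform,
an autoequivalence of $D^b_c(\Aff^1,\Qlbar)$.
\begin{enumerate}[\upshape (F1)]
\item The local Fourier transform $W\mapsto W^\sharp$ from $\infty$ to $\infty$
is an autoequivalence of the category of $\ell$-adic representations
of the local Galois group all of whose slopes exceed $1$.
We have $\Sw(W^\sharp)=\Sw(W)$ and $\dim W^\sharp=\Sw(W)-\dim W$.
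\item Let $\cV$ be lisse on $\Aff^1$, with all slopes at $\infty$ exceeding $1$.
Then $\FT(\cV[1])=\cG[1]$, with $\cG$ lisse on $\Aff^1$
and $\cG_\infty\simeq\cV_\infty^\sharp$.
The same holds for the inverse transforms.
\item Let $\cV$ be lisse of rank $n$ on $\Gm$, tame at $0$,
with all slopes at $\infty$ exceeding $1$,
and let $\cV_!$ be its extension by zero to $\Aff^1$.
Then $\FT(\cV_![1])=\cG[1]$, with $\cG$ lisse on $\Aff^1$
and $\cG_\infty\simeq\cV_\infty^\sharp\oplus T$.
Here $T$ is tame of dimension $n$,
and $\det T|_I$ is trivial if and only if $\det\cV$ is unramified at $0$.
\end{enumerate}

\begin{lemma}
\label{L:fourier}
Let $W$ be an irreducible representation of $\cW_F$
with finite image and slope greater than $1$.
\begin{enumerate}[\upshape (a)]
\item If $W^\sharp$ extends, then $W$ extends.
\item If $W$ is unobstructed, then $W^\sharp$ is unobstructed.
\end{enumerate}
\end{lemma}

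\begin{proof}
By (F1), $W^\sharp$ is irreducible,
so it has finite image on $I$ by the local monodromy theorem.
A Weil sheaf extending it is \'etale up to an unramified twist,
so (a) follows from (F2).

For (b), put $n=\dim W$ and $w=\Sw(W)$.
By the Katz--Gabber theorem, $W|_I$ is the local monodromy at $\infty$
of a lisse sheaf $\cV$ on $\Gm$ over $\kbar$
that has finite monodromy and is tame at $0$.
Let $\cG$ and $T$ be as in (F3), so $\cG$ has rank $w$.

The $p$-primary part of $\det\cV$ is unramified at $0$.
Its prime-to-$p$ part is a Kummer sheaf unramified at $\infty$, hence trivial.
Thus $\det T$ is trivial.
Since $\det\cG$ is lisse on $\Aff^1_{\kbar}$, it has $p$-power order,
and therefore so does $\det W^\sharp|_I$.

Since $\FT$ is an equivalence,
$R\Hom(\cV_!,\cV_!)\simeq R\Hom(\cG,\cG)$,
so $\chi(\Gm,\End\cV)=\chi(\Aff^1,\End\cG)$.
Explicitly,
\[
 -\Sw(\End W)=w^2-\Sw(\End W^\sharp)-2nw,
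\]
or $\Sw(\End W)-n^2=\Sw(\End W^\sharp)-(w-n)^2$.
Also $\dim\End_I(W)=\dim\End_I(W^\sharp)$, by (F1) over $\kbar$.
Hence the integer
\[
 a(\End W)-2n^2=\Sw(\End W)-n^2-\dim\End_I(W)
\]
is unchanged when $W$ is replaced by $W^\sharp$.
\end{proof}

\section{Construction of invariant linear forms}
\label{s:forms}

In this section $n\ge2$, and $\pi$ is a minimal supercuspidal representation
of depth $s/e\ge2$ with $\omega_\pi|_{k^\times}=1$.
We keep the notation of Section~\ref{s:types}.
Call $\pi$ \defi{exceptional} if its depth is $2$
and $E/F$ is unramified of degree $2$.
Our goal is the following.

\begin{theorem}
\label{T:forms}
If $\pi$ is not exceptional, then $\pi$ has level one.
\end{theorem}

\subsection{Frames}

A \defi{frame} is a $k$-subspace $S\subset L_1$
that maps isomorphically onto $L_1/uL_1$.
Given a frame, we regard $\GL(S)$ as a subgroup of $\GL_n(F)$,
and we put $\Delta_S=\GL(S)\cap J$.
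This finite group contains $k^\times$.

\begin{lemma}
\label{L:frame}
If $\Lambda^{\Delta_S}\ne0$ for some frame $S$, then $\pi$ has level one.
\end{lemma}

\begin{proof}
The group $\Gamma_S=\GL_{k[t]}(k[t]\otimes_kS)$ is conjugate to $\Gamma$.
An element of $\Gamma_S\cap E^\times J$ has determinant in $k^\times$,
so it lies in $J$ and preserves $L_1$.
Since $k[t]\cap\oo=k$, this gives $\Gamma_S\cap E^\times J=\Delta_S$.
Choose a nonzero $\Delta_S$-invariant linear form $\lambda$ on $\Lambda$.
For $\varphi\in\cInd\Lambda$, the sum
$\sum_{g\in\Delta_S\backslash\Gamma_S}\lambda(\varphi(g))$ is finite.
It defines a $\Gamma_S$-invariant form,
which is nonzero on the functions supported on $E^\times J$.
Apply Proposition~\ref{P:dictionary}.
\end{proof}

\subsection{Twisted centralizers}

Let $k'$ be a field with $k\subseteq k'\subseteq k_E$.
Write $x\mapsto x^\phi$ for the entrywise $q$th power map on matrices over $k'$,
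and $\Phi$ for the coordinatewise $q$th power map on column vectors,
so that $\Phi x=x^\phi\Phi$.
For $b\in M_m(k')$, let
\[
 Z(b)=\{x\in\GL_m(k'): bx^\phi=xb\}
\]
be the centralizer of $b\Phi$.

\begin{definition}
\label{D:good}
The matrix $b$ is \defi{good} if one of the following holds:
\begin{enumerate}[\upshape (i)]
\item The order of $Z(b)$ is prime to $p$,
and $Z(b)v\subseteq k^\times v$ for some nonzero $v\in k'^m$.
\item We have $q=2$, $k'=\F_4$, $m=2$, and $|Z(b)|=2$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{L:good exists}
For each $m\ge1$ there is a good matrix in $M_m(k')$.
If $[k':k]=2$, there is an invertible one.
\end{lemma}

\begin{proof}
Let $d=[k':k]$.
Giving $b$ amounts to making $k'^m$ a module over the twisted polynomial ring
$R=k'[X;\phi]$, and $Z(b)$ is the automorphism group of this module.
If $P\in k[Y]$ is monic and irreducible of degree $r$, with $P\ne Y$,
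then $R/(P(X^d))$ is a central simple algebra of degree $d$ over $\F_{q^r}$.
It is split, so its simple module $N_P$ has dimension $r$ over $k'$
and endomorphism ring $\F_{q^r}$.
Also, $X$ is bijective on $N_P$.

For $m=1$, take the module $N_{Y-1}$.
For $m\ge2$, take $N_{Y-1}\oplus N_P$, with $P\ne Y,Y-1$ of degree $m-1$.
Then (i) holds for every nonzero $v\in N_{Y-1}$.
Such a $P$ exists unless $q=m=2$.
In that case, replace $N_P$ by the module $k'$ with $X=0$.

For the last assertion, only the case $q=m=2$ and $k'=\F_4$ remains.
Take $b=\left(\begin{smallmatrix}1&\omega\\0&1\end{smallmatrix}\right)$
with $\omega\notin\F_2$.
An element $x\in Z(b)$ commutes with
$(b\Phi)^2=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$,
hence with $b$, so $x=x^\phi$.
Thus $|Z(b)|=2$.
\end{proof}

\begin{lemma}
\label{L:fixed vector}
Identify $L_1/L_2$ with $k'^m$ as a $k'$-vector space, and let $b$ be good.
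Suppose that $k^\times\le\Delta\le J$,
and that $\Delta$ acts faithfully on $L_1/L_2$, through a subgroup of $Z(b)$.
Then $(\kappa'\otimes\sigma)^\Delta\ne0$
for every nonzero $\Delta$-stable subspace $\kappa'$ of $\kappa$.
\end{lemma}

\begin{proof}
The restriction of $\sigma$ to the stabilizer of a nonzero vector of $L_1/L_2$
is induced from a nondegenerate character of a Sylow $p$-subgroup
\cite{gelfand}.

In case (i) of Definition~\ref{D:good},
we have $\Delta=k^\times\times\Delta_0$, where $\Delta_0$ fixes $v$.
Since $p\nmid|\Delta_0|$, Mackey's formula shows that $\sigma|_{\Delta_0}$
is a multiple of the regular representation.
The same is then true of $\kappa'\otimes\sigma$.
Finally, $k^\times$ acts on $\Lambda$ by $\omega_\pi$, hence trivially.

In case (ii), we may assume that $|\Delta|=2$.
Then $k_E=\F_4$, since $\F_{16}^\times$ has odd order.
The restriction of $\sigma$ to a Sylow $2$-subgroup of $\GL_2(\F_4)$
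is the sum of the three nontrivial characters.
So the generator of $\Delta$ has both eigenvalues $\pm1$ on $\sigma$,
and it has the eigenvalue $1$ on $\kappa'\otimes\sigma$.
\end{proof}

Next consider $h\times h$ block matrices with blocks in $M_m(k')$.
The words ``triangular'' and ``diagonal'' refer to these blocks.
Put $i^*=h+1-i$.
For $b\in M_m(k')$, let $B(b)$ be the matrix whose $(1,1)$ block is $b$,
whose $(i,i^*)$ block is the identity for each $i<i^*$,
and whose other blocks are zero.
(These antidiagonal positions form Kostant's cascade \cite{kostant}.)

\begin{lemma}
\label{L:cascade}
Let $B=B(b)$, and let $x$ be lower triangular.
If $Bx^\phi-xB$ is strictly lower triangular,
then $x$ is diagonal and $bx_{11}^\phi=x_{11}b$.
\end{lemma}

\begin{proof}
For $i\le j$ and $(i,j)\ne(1,1)$, we have
\begin{equation}
\label{E:blocks}
 (Bx^\phi-xB)_{ij}=[\,i<i^*\,]\,x_{i^*j}^\phi-[\,j^*<j\,]\,x_{ij^*},
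\end{equation}
where a bracket is $1$ if its condition holds and $0$ otherwise.
Let $r>c$.
If $r+c\le h+1$, take $(i,j)=(r,c^*)$;
the right side is $-x_{rc}$, because $x_{r^*c^*}=0$.
If $r+c>h+1$, take $(i,j)=(r^*,c)$;
the right side is $x_{rc}^\phi$, for the same reason.
Thus $x_{rc}=0$.
The $(1,1)$ block of $Bx^\phi-xB$ is now $bx_{11}^\phi-x_{11}b$.
\end{proof}

\begin{remark}
\label{R:faithful}
Suppose that a frame $S$ is a direct sum of subspaces $S^{(i)}\subset L_i$,
for $1\le i\le e$, with $S^{(i)}$ mapping isomorphically onto $L_i/L_{i+1}$.
Then a subgroup of $\Delta_S$ preserving every $S^{(i)}$
acts faithfully on $L_1/L_2$.
Indeed, by (T2), an element of $J$ that is trivial on $L_1/L_2$
is trivial on every $L_i/L_{i+1}$.
\end{remark}

\subsection{Nonintegral depth}

\begin{proposition}
\label{P:nonintegral}
If $e\nmid s$, then $\pi$ has level one.
\end{proposition}

\begin{proof}
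Let $h=\gcd(e,s)$, $r=e/h\ge2$, $m=n/e$, and $k'=k$.
Choose $\gamma\in u^\Z\beta^\Z$ with $\gamma L_i=L_{i+h}$.
Choose a good $b\in M_m(k)$, and let $B=B(b)$ act on
$M=M_1\oplus\dots\oplus M_h$, where each $M_i$ is $k^m$.
Choose a $k$-linear map $\iota_1\colon M\to L_1$
that sends $M_i$ into $L_i$ and isomorphically onto $L_i/L_{i+1}$.
Extend it $F$-linearly, and put
\[
 \iota_j=\gamma^{j-1}\iota_1(1+uB)^{-1}\qquad(2\le j\le r+1).
\]
Then
\begin{equation}
\label{E:shift}
 \gamma\iota_1=\iota_2(1+uB),\qquad
 \gamma\iota_j=\iota_{j+1}\quad(2\le j\le r).
\end{equation}
Since $uL_1=L_{e+1}$, the map $\iota_j$ sends $M_i$ into $L_{(j-1)h+i}$
and isomorphically onto the corresponding graded piece.
So if $S_j=\iota_j(M)$, then $S=S_1\oplus\dots\oplus S_r$ is a frame.

Let $x\in\Delta_S$.
Since $s>2e$, Lemma~\ref{L:types}(a) gives
\begin{equation}
\label{E:precision}
 \gamma x-x\gamma\in\fP^{e+h+1}.
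\end{equation}
Thus $x$ and $\gamma$ commute on $L_1/L_{e+h+1}=S\oplus S_{r+1}$.
On this quotient, \eqref{E:shift} becomes
$\gamma\iota_j=\iota_{j+1}$ for $1\le j\le r$, and $\gamma S_{r+1}=0$.
Hence, computing in the quotient,
\[
 S_1\oplus\dots\oplus S_j=\{y\in S:\gamma^iy\in S\text{ for }1\le i\le r-j\}.
\]
It follows that $x$ preserves this subspace.
It also preserves $S\cap L_{(j-1)h+1}=S_j\oplus\dots\oplus S_r$,
so it preserves each $S_j$ with $j\le r$.
Commutation with $\gamma$ on the quotient now shows that
there is a single lower triangular $z\in\GL(M)$
such that $x\iota_j=\iota_jz$ for $1\le j\le r$.

Return to $F^n$.
Since $r\ge2$, equation \eqref{E:shift} yields
\[
 (\gamma x-x\gamma)\iota_1=u\,\iota_2\,(Bz-zB).
\]
By \eqref{E:precision}, the left side maps $M_i$ into $L_{e+h+i+1}$.
On the other hand, $u\iota_2$ maps each $M_i$ isomorphically onto
$L_{e+h+i}/L_{e+h+i+1}$.
So $Bz-zB$ is strictly lower triangular.
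By Lemma~\ref{L:cascade}, $z$ is diagonal and $z_{11}\in Z(b)$.
Remark~\ref{R:faithful} and Lemma~\ref{L:fixed vector}
give $\Lambda^{\Delta_S}\ne0$, and Lemma~\ref{L:frame} applies.
\end{proof}

\subsection{Integral depth}
\label{s:integral}

Assume now that $e\mid s$.
Regard $k_E$ as a subfield of $\oo_E$.
Let $\gamma=u^{s/e}\beta$, and let $\zeta\in k_E$ be its residue class.
By Lemma~\ref{L:types}(b), $\zeta^q\ne\zeta$.
Put
\[
 k'=\begin{cases}k_E&\text{if }e=1,\\ k(\zeta)&\text{if }e>1,\end{cases}
 \qquad d=[k':k]\ge2,\qquad h=e,\qquad m=\frac{n}{de}.
\]
The $k'$-vector space $M=L_1/uL_1$ is filtered by the subspaces $L_i/uL_1$.
Choose a $k'$-basis adapted to this filtration.
Then $M$ is a sum of $h$ copies of $k'^m$,
and the maps preserving the filtration are the lower triangular ones.
We have
\[
 \End_k(M)=\bigoplus_{j\in\Z/d\Z}\fe_j,\qquad \fe_j=\End_{k'}(M)\,\Phi^j,
\]
and this decomposition is compatible with the blocks.

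A frame $S$ identifies $\End_\oo(L_1)$ with $\End_k(M)[[u]]$.
An element lies in $\fA$, respectively $\fP$,
if and only if its constant term is lower triangular,
respectively strictly lower triangular.
Write $\gamma=\gamma_0+u\gamma_1+\cdots$.
Here $\gamma_0$ is $k'$-linear and independent of $S$,
and $\gamma_0-\zeta$ is nilpotent.

\begin{lemma}
\label{L:integral}
Let $b\in M_m(k')$ and $B=B(b)$.
There is a frame $S$ for which the $\fe_1$-component of $\gamma_1$ is $B\Phi$.
For this frame, each $x\in\Delta_S$ is $k'$-linear,
and both $x$ and $Bx^\phi-xB$ are lower triangular.
If $s>2e$, then $Bx^\phi-xB$ is strictly lower triangular.
\end{lemma}

\begin{proof}
Replacing $S$ by $(1+uy)S$ replaces $\gamma_1$ by $\gamma_1+[\gamma_0,y]$.
On $\fe_1$, the map $[\zeta,\cdot\,]$ is left multiplication by $\zeta-\zeta^q$,
and $[\gamma_0,\cdot\,]$ differs from it by a commuting nilpotent map.
So $[\gamma_0,\cdot\,]$ is bijective on $\fe_1$, and $S$ exists.

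Let $x\in\Delta_S$.
By Lemma~\ref{L:types}(a), $[\gamma,x]$ lies in $\fP^e=u\fA$,
and it lies in $u\fP$ if $s>2e$.
Thus $[\gamma_0,x]=0$, and $[\gamma_1,x]$ is lower triangular,
strictly so if $s>2e$.
Since $\zeta$ is a power of $\gamma_0$, the map $x$ is $k(\zeta)$-linear.
If $e=1$, it is $k_E$-linear by (T2).
Therefore the $\fe_1$-component of $[\gamma_1,x]$ is $(Bx^\phi-xB)\Phi$.
\end{proof}

\begin{corollary}
\label{C:integral}
If $e\mid s$ and $s>2e$, then $\pi$ has level one.
\end{corollary}

\begin{proof}
Take $b$ good in Lemma~\ref{L:integral}.
By Lemma~\ref{L:cascade}, each $x\in\Delta_S$ is diagonal with $x_{11}\in Z(b)$.
Apply Remark~\ref{R:faithful} and Lemmas \ref{L:fixed vector} and~\ref{L:frame}.
\end{proof}

\subsection{Depth two}

Assume that $s=2e$, and keep the notation of Section~\ref{s:integral}.
Lemma~\ref{L:integral} no longer controls the diagonal blocks of $Bx^\phi-xB$.
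We control them by passing to the stabilizer of a character
of a subgroup of $U^e\le J^1$.

Let $\fl=\fA/\fP$, the algebra of diagonal $k$-linear endomorphisms of $M$,
with its decomposition $\fl=\bigoplus_j\fl_j$ by semilinearity.
Write $\overline y$ for the image in $\fl$ of $y\in\fA$.
Traces on $\fl$ are taken over $k$.
The trace vanishes on $\fl_j$ for $j\ne0$,
so the trace form pairs $\fl_1$ perfectly with $\fl_{-1}$.
Let $B$ and $S$ be as in Lemma~\ref{L:integral}.
For $x\in\Delta_S$, let $\delta(x)\in\fl_1$
be the diagonal part of $x^{-1}(Bx^\phi-xB)\Phi$.

\begin{lemma}
\label{L:heisenberg}
Let $\fa\subseteq\fl_{-1}$ be a $k$-subspace normalized by $\Delta_S$.
Suppose that there is a $\Delta_S$-invariant function $Q\colon\fa\to k$ with
\begin{equation}
\label{E:Q}
 Q(y+y')=Q(y)+Q(y')-\tr(\zeta yy')\qquad(y,y'\in\fa).
\end{equation}
Then $\Delta'=\{x\in\Delta_S:\tr(\delta(x)\fa)=0\}$
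is a subgroup containing $k^\times$,
and there is a nonzero $\Delta'$-stable subspace $\kappa'\subseteq\kappa$
such that $(\kappa'\otimes\sigma)^{\Delta'}$ injects into $\Lambda^{\Delta_S}$.
\end{lemma}

\begin{proof}
Let $A=\{1+uy:y\in\fA,\ \overline y\in\fa\}$.
This is a group between $U^{e+1}$ and $U^e$, normalized by $\Delta_S$.
Define
\[
 \xi(1+uy)=\psi\bigl(\tr(u^{-1}\gamma y)\bigr)\,\psi_0\bigl(Q(\overline y)\bigr).
\]
Since $\psi(\tr(\gamma yy'))=\psi_0(\tr(\zeta\overline y\,\overline{y}'))$,
equation \eqref{E:Q} shows that $\xi$ is a character of $A$.
It extends $\psi_\beta|_{U^{e+1}}$.
By (T4), $\kappa|_A$ is therefore a sum of twists of $\xi$
by characters of $\fa$.

For $z\in\fA$, the commutator of $1+uy$ and $1+uz$ lies in $U^{2e}$,
and it acts on $\kappa$ by the scalar
$\psi_0(\tr(\zeta[\overline y,\overline z]))
=\psi_0(\tr([\overline z,\zeta]\overline y))$.
As $\overline z$ runs through $\fl_1$, so does $[\overline z,\zeta]$.
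Hence $U^e$ permutes the twists of $\xi$ transitively,
and the $\xi$-eigenspace $\kappa'$ of $\kappa$ is nonzero.

For $x\in\Delta_S$ and $g=1+uy\in A$, we have
\[
 \xi(xgx^{-1})/\xi(g)
 =\psi\bigl(\tr(u^{-1}(x^{-1}\gamma x-\gamma)y)\bigr)
 =\psi_0\bigl(\tr(\delta(x)\overline y)\bigr),
\]
because $u^{-1}(x^{-1}\gamma x-\gamma)$ lies in $\fA$
and its image in $\fl$ has $\fl_1$-component $\delta(x)$.
So $\Delta'$ is the stabilizer of $\xi$ in $\Delta_S$.
Since $A$ acts trivially on $\sigma$,
the translates of $\kappa'\otimes\sigma$ under $\Delta_S$
span a copy of $\Ind_{\Delta'}^{\Delta_S}(\kappa'\otimes\sigma)$ in $\Lambda$.
Take invariants.
\end{proof}

\begin{proposition}
\label{P:depth two}
If $s=2e$ and $\pi$ is not exceptional, then $\pi$ has level one.
\end{proposition}

\begin{proof}
By Remark~\ref{R:faithful} and Lemmas \ref{L:frame}, \ref{L:fixed vector}
and~\ref{L:heisenberg}, it suffices to choose $S$, $\fa$ and $Q$
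so that each $x\in\Delta'$ is diagonal with $x_{11}\in Z(b)$,
for a fixed good $b$.

\emph{Case 1: $d\ge3$.}
Take $B=B(b)$ with $b$ good, $\fa=\fl_{-1}$, and $Q=0$.
Equation \eqref{E:Q} holds because the trace vanishes on $\fl_{-2}$.
If $x\in\Delta'$, then $\delta(x)=0$,
so $Bx^\phi-xB$ is strictly lower triangular.
Apply Lemma~\ref{L:cascade}.

\emph{Case 2: $d=2$.}
Since $\pi$ is not exceptional, $e\ge2$.
Here $\Phi^2=1$ and $\fl_{-1}=\fl_1$.
Let $b$ be good and invertible.
Choose the basis of $M$ so that the isomorphism
$\varpi^{e-1}\colon L_1/L_2\to L_e/L_{e+1}$ has matrix $b^\phi$,
and apply Lemma~\ref{L:integral} with $B=B(0)$.
Let $x\in\Delta_S$.
By (T2), $x_{ee}b^\phi=b^\phi x_{11}$.
Since $Bx^\phi-xB$ is lower triangular, \eqref{E:blocks} gives
\begin{equation}
\label{E:pairs}
 x_{ii}=x_{i^*i^*}^\phi\qquad(i<i^*).
\end{equation}
These two relations show that $x_{11}b=bx_{11}^\phi$, so $x_{11}\in Z(b)$.

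Choose $c\in k'$ with $c^{q+1}=1$ and $c\ne1$.
Let $\fa$ consist of the $y=(y_1,\dots,y_e)\in\fl_1$
such that $y_{i^*}=c\,\Phi y_i\Phi$ for $i<i^*$, and $y_i=0$ for $i=i^*$.
By \eqref{E:pairs}, $\Delta_S$ normalizes $\fa$.
For $y,y'\in\fa$ and $i<i^*$, we have $y_{i^*}y'_{i^*}=\Phi y_iy_i'\Phi$, so
\[
 \tr(\zeta yy')=(\zeta+\zeta^q)\sum_{i<i^*}\tr(y_iy_i').
\]
For endomorphisms $v,v'$ of a $k$-vector space, we have
\[
 \tr\textstyle\bigwedge^2(v+v')-\tr\bigwedge^2v-\tr\bigwedge^2v'
 =\tr v\,\tr v'-\tr(vv').
\]
Each $y_i$ has trace zero, so the conjugation-invariant function
\[
 Q(y)=(\zeta+\zeta^q)\sum_{i<i^*}\tr\textstyle\bigwedge^2y_i
\]
satisfies \eqref{E:Q}.

For $i<i^*$, the $i$th and $i^*$th blocks of $\delta(x)$ are
\[
 \delta_i=x_{ii}^{-1}x_{i^*i}^\phi\Phi,\qquad
 \delta_{i^*}=-x_{i^*i^*}^{-1}x_{i^*i}\Phi=-\Phi\delta_i\Phi,
\]
and the middle block, if there is one, is zero.
Since $\Phi\delta_{i^*}$ commutes with $c$, we obtain
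\[
 \tr(\delta(x)y)=\sum_{i<i^*}\tr\bigl((1-c)\delta_iy_i\bigr)\qquad(y\in\fa).
\]
The blocks $y_i$ with $i<i^*$ are arbitrary, and $c\ne1$.
So $x\in\Delta'$ implies $\delta(x)=0$,
and then $x$ is diagonal by Lemma~\ref{L:cascade}.
\end{proof}

Propositions \ref{P:nonintegral} and~\ref{P:depth two}
and Corollary~\ref{C:integral} together prove Theorem~\ref{T:forms}.

\section{The classification}
\label{s:classification}

\subsection{Exceptional representations}

\begin{lemma}
\label{L:exceptional}
Let $\pi$ be exceptional, with parameter $W$.
If $W$ is unobstructed, then $W$ extends.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:types}(b) and \eqref{E:BHK}, $a(\End W)=2n^2-n$.
So $n=2$ and $a(\End W)=6$.
By (T5), $W$ is induced from a character of $\cW_{F_2}$.
Thus $W|_I=\chi_1\oplus\chi_2$,
where the $\chi_i$ are distinct characters exchanged by Frobenius.
The product $\chi_1\chi_2$ has $p$-power order,
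and $\Sw(\chi_1\chi_2^{-1})=2$.
If $\chi_1$ has $p$-power order, then the inducing character extends
over $\F_{q^2}$, and we take the direct image.
So assume that neither $\chi_i$ has $p$-power order.

Work over $\kbar$.
By the Katz--Gabber theorem, there is a lisse rank~$1$ sheaf $\cL$ on $\Aff^1$
whose monodromy at $\infty$ is the $p$-primary part of $\chi_2$.
The character $\chi_1\cL_\infty^{-1}$ has slope $2$,
so by (F1) it is $\chi_0^\sharp$ for a character $\chi_0$ of slope $2$.
The character $\chi_0$ of $I$ has finite order,
since it is defined over a finite field.
Apply (F3) to its Katz--Gabber extension, and tensor the result with $\cL$.
This gives a lisse sheaf $\cH$ on $\Aff^1$
with $\cH_\infty=\chi_1\oplus\chi_2\theta$ for a tame character $\theta$.
Both $\det\cH$ and $\chi_1\chi_2$ have $p$-power order, so $\theta=1$.
The sheaf $\cH$ is irreducible,
since a constituent of rank $1$ would have $p$-power order.

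The Frobenius conjugate $\cH'$ of $\cH$ has the same local monodromy.
By \eqref{E:GOS},
$\chi(\PP^1,j_*(\cH^\vee\otimes\cH'))=8-6>0$.
So $H^0$ or $H^2$ is nonzero, and $\cH\simeq\cH'$.
This makes $\cH$ a Weil sheaf on $\Aff^1_k$.
Its local representation is induced from an extension of $\chi_1$
to $\cW_{F_2}$, and hence is an unramified twist of $W$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{T:main} and~\ref{T:galois}]
The theorems are equivalent by Proposition~\ref{P:dictionary},
and necessity is Proposition~\ref{P:necessity}.
If a representation of $\cW_{F_r}$ extends over $\F_{q^r}$,
then the direct image of an extension extends the induced representation.
Since $q$ is arbitrary, it remains to show that
each unobstructed representation $W$ of $\cW_F$ extends.

We use induction on $n=\dim W$.
By Remark~\ref{R:twist}, we may assume that $n\ge2$
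and that the corresponding $\pi$ is minimal.
After an unramified twist, $W$ has finite image.
Let $\mu$ be its slope, and let $f=\dim\End_I(W)$.

\emph{Case 1: $\mu\le1$.}
The slopes of $\End W$ are at most $\mu$, so
\[
 2(n^2-1)\le a(\End W)\le(1+\mu)(n^2-f).
\]
Thus $\mu=1$ and $f=1$.
By (T5), $s=e=n$, so $k_E=k$.
This contradicts Lemma~\ref{L:types}(b), so this case does not arise.

\emph{Case 2: $1<\mu<2$.}
By Lemma~\ref{L:fourier}(b), $W^\sharp$ is unobstructed.
Its dimension is $(\mu-1)n<n$, so it extends.
By Lemma~\ref{L:fourier}(a), $W$ extends.

\emph{Case 3: $\mu\ge2$.}
If $\pi$ is exceptional, apply Lemma~\ref{L:exceptional}.
Otherwise apply Theorem~\ref{T:forms} and Proposition~\ref{P:dictionary}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:explicit}]
(a) This follows from Remark~\ref{R:twist} and Theorem~\ref{T:forms}.

(b) Here $e=n$, so $W|_I$ is irreducible
and $W$ is not induced from any $\cW_{F_r}$ with $r>1$.
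By \eqref{E:BHK}, $a(\End W)=n^2-1+s(n-1)$.
This is at least $2(n^2-1)$ if and only if $s\ge n+1$.

(c) If the depth is at most $1$, then $W$ is not unobstructed, by Case~1 above.
So only $r=2$ is possible in Theorem~\ref{T:main}.
Depth $3/2$ is covered by (b), and depth greater than $2$ by (a).
At depth $2$, Lemma~\ref{L:types}(b) shows that $\pi$ is exceptional.
Then $a(\End W)=6$, so $W$ is unobstructed.
\end{proof}

\end{document}
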